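\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\M}{\mathbb{M}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\NTP}{\mathrm{NTP}}
\newcommand{\TP}{\mathrm{TP}}
\newcommand{\inp}{\mathrm{inp}}
\DeclareMathOperator{\bdn}{bdn}
\DeclareMathOperator{\tp}{tp}

\begin{document}

\title{Burden is sub-additive}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\bdn(ab/C)\leq\bdn(a/C)+\bdn(b/aC)$ in every first-order theory. This replaces Chernikov's multiplicative bound by the optimal one, confirms his conjecture for $\NTP_2$ theories, and answers his question for arbitrary theories. We also show: the burden of a product is the sum of the burdens; given a tuple of burden $m$ and a mutually indiscernible array, all but at most $m$ of the rows can be made mutually indiscernible over the tuple while fixing one column; the burden of an $\NTP_2$ type is witnessed by parameters which are tuples of its realizations, which solves another problem of Chernikov.
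\end{abstract}

\maketitle

\section*{Introduction}

The purpose of this paper is to prove that the inequality
\begin{equation}\label{eq:main}
\bdn(ab/C)\leq\bdn(a/C)+\bdn(b/aC)
\end{equation}
holds for all tuples $a,b$ and all sets $C$ in every complete theory. Burden was introduced by Adler \cite{Adl07} as a version for types of Shelah's invariant $\kappa_{\inp}$ \cite[Ch.~III]{She90}. It serves as a dimension in $\NTP_2$ theories. It agrees with dp-rank in NIP theories, and in simple theories it is the supremum of the weights of the complete extensions of a type.

Let us recall what was known. Chernikov \cite[Theorem 2.5]{Che14} proved that in any theory
\[
\bdn(ab/C)+1\leq(\bdn(a/C)+1)\cdot(\bdn(b/aC)+1).
\]
This gives \eqref{eq:main} when a term on the right is infinite. But for an $n$-tuple in an $\inp$-minimal theory it gives the bound $2^n-1$, where \eqref{eq:main} gives $n$. He conjectured that burden is sub-additive in $\NTP_2$ theories \cite[Conjecture 2.7]{Che14} and asked whether this holds in all theories; see also \cite[Section 5]{BC14}. In simple theories sub-additivity follows from that of weight, and in NIP theories it is a theorem of Kaplan, Onshuus and Usvyatsov \cite{KOU13}. Takahashi \cite{Tak25} extended their proof to theories with dependent dividing. For simple theories that hypothesis is a form of stable forking, and the stable forking conjecture has since been refuted by Freitag and Mutchnik \cite{FM26}. Both the conjecture and the question of Chernikov are recorded as open in \cite[Section 4]{CJ26}.

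\medskip

The paper is organized as follows.

Section \ref{sec:prelim} contains the preliminaries. In particular, a tuple and a mutually indiscernible array with $N$ rows give rise to an $N$-dimensional indiscernible grid of conjugates of the tuple. Lemma \ref{lem:free}(3) adapts the treatment of array-dividing by Ben Yaacov and Chernikov \cite{BC14}.

In Section \ref{sec:sep} we call a family of sets separated if it can be covered by a row of an $\inp$-pattern, and prove two elementary lemmas about this notion.

Section \ref{sec:trans} is the core of the paper. We prove that for the slices of an indiscernible grid in an $\NTP_2$ type, failure of separation is transitive (Proposition \ref{prop:trans}). This takes the place of the transitivity of forking in the computation of weight. Twice in the proof, the non-existence of a configuration is expressed by a formula, and this formula is then used to build a pattern. A device of this kind also appears in Chernikov's proof that $\mathrm{SOP}_2=\mathrm{SOP}_3$ \cite{Che26}.

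In Section \ref{sec:subadd} we characterize burden by the number of rows one has to discard in order to make an array mutually indiscernible over a tuple (Theorem \ref{thm:rows}). The statement is modelled on the corresponding one for dp-rank in \cite{KOU13}, and strengthens \cite[Lemma 2.4]{Che14}, which retains a single row. From it we deduce \eqref{eq:main} (Theorem \ref{thm:main}). Equality holds for products (Corollary \ref{cor:product}), so the bound is optimal.

In Section \ref{sec:inside} we show that the burden of an $\NTP_2$ type, in any theory, is witnessed by tuples of its realizations (Theorem \ref{thm:inside}). This solves \cite[Problem 5.8]{Che14}. It was known for NIP types, for simple theories and under dependent dividing \cite[Lemma 5.6, Proposition 5.9]{Che14}; for dp-rank see also Kaplan and Simon \cite{KS14}.

\section{Preliminaries}\label{sec:prelim}

We work in a monster model $\M$ of an arbitrary complete theory $T$. Parameter sets and tuples are small, and tuples may be infinite. All intervals are intervals of $\Q$.

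An \emph{array} is a family $(\bar c_i)_{i\in I}$ of \emph{rows} $\bar c_i=(c_{i,s})_{s\in\Q}$. It is \emph{mutually indiscernible} over $C$ if each row is indiscernible over $C$ and the other rows. For $S\subseteq I$, $u\in\Q^S$ and $s\in\Q$ we write
\[
c_u=(c_{i,u(i)})_{i\in S},\qquad c_{S,s}=(c_{i,s})_{i\in S}.
\]
By compactness, it makes no difference below that rows are indexed by $\Q$ rather than $\omega$.

\begin{defn}
Let $p(x)$ be a consistent partial type. An \emph{$\inp$-pattern} in $p$ of depth $|I|$ is given by an array $(\bar c_i)_{i\in I}$, formulas $\phi_i(x,y_i)$ and numbers $k_i<\omega$ such that
\begin{itemize}
\item $\{\phi_i(x,c_{i,s})\}_{s\in\Q}$ is $k_i$-inconsistent for each $i\in I$;
\item $p(x)\cup\{\phi_i(x,c_{i,u(i)})\}_{i\in I}$ is consistent for each $u\in\Q^I$.
\end{itemize}
The \emph{burden} $\bdn(p)$ is the supremum of the depths of such patterns (a cardinal or $\infty$), and $\bdn(a/C)=\bdn(\tp(a/C))$. The type $p$ is $\NTP_2$ if it has no $\inp$-pattern of infinite depth in which $\phi_i$ and $k_i$ are independent of $i$.
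\end{defn}

By compactness and the pigeonhole principle, $p$ is $\NTP_2$ if and only if $\bdn(p)<\infty$.

\begin{fact}\label{fact:basic}
Let $p(x)$ be a partial type over $C$.
\begin{enumerate}
\item \cite[Lemma 2.2]{Che14} If $p$ has an $\inp$-pattern of depth $\kappa$, then it has one whose array is mutually indiscernible over $C$. Consequently some completion of $p$ over $C$ has one too.
\item \cite[Theorem 2.5]{Che14} If $\tp(ab/C)$ has an $\inp$-pattern of depth $\kappa_1\times\kappa_2$, then $\tp(a/C)$ has one of depth $\kappa_1$ or $\tp(b/aC)$ has one of depth $\kappa_2$. Consequently, if $p$ is $\NTP_2$ then so is $p(x_1)\cup\dots\cup p(x_q)$ for every $q<\omega$.
\end{enumerate}
\end{fact}

Since we may name the base set by constants, from now on we take it to be empty in all lemmas and proofs.

\begin{defn}
A family $(e_u)_{u\in\Q^I}$ is an \emph{indiscernible grid} if for all $n$ the type of $(e_{u_1},\dots,e_{u_n})$ is determined by the order types of the tuples $(u_1(i),\dots,u_n(i))$, $i\in I$.
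\end{defn}

\begin{lem}\label{lem:grid}
Let $(\bar c_i)_{i\in I}$ be mutually indiscernible and let $a$ be a tuple. Then there is an indiscernible grid $(e_u)_{u\in\Q^I}$ such that $e_uc_u\equiv ac_{I,0}$ for all $u$.
\end{lem}

\begin{proof}
Suppose first that $I$ is finite. As $c_u\equiv c_{I,0}$, we can choose $e'_u$ with $e'_uc_u\equiv ac_{I,0}$. Given $n$ and finitely many formulas, the product Ramsey theorem \cite{GRS90} gives $n$-element sets $F_i\subseteq\Q$ such that $(e'_u)_{u\in\prod_iF_i}$ is indiscernible with respect to these formulas. The type of $(c_{i,s})_{i\in I,s\in F_i}$ is the same for all choices of $n$-element sets $F_i$, so we conclude by compactness.

For infinite $I$, it is enough to meet the requirements concerning a finite set $U\subseteq\Q^I$ of indices. The coordinates $i\in I$ induce only finitely many quasi-orders on $U$. After reindexing each row by an automorphism of $(\Q,<)$, we may therefore assume that $i\mapsto(u(i))_{u\in U}$ takes finitely many values. Merge the rows with the same value into a single row and apply the finite case.
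\end{proof}

\begin{defn}
Let $(\bar c_i)_{i\in I}$ be mutually indiscernible over $C$. A set $S\subseteq I$ is \emph{free for $a$} (over $C$) if there is an array $(\bar c'_i)_{i\in S}$ which is mutually indiscernible over $Ca$ and has the same type as $(\bar c_i)_{i\in S}$ over $Cc_{S,0}$.
\end{defn}

\begin{lem}\label{lem:free}
Let $(\bar c_i)_{i\in I}$ be mutually indiscernible, $S\subseteq I$ and $\pi_S(x,y)=\tp(a,c_{S,0})$.
\begin{enumerate}
\item $S$ is free for $a$ if and only if $\Gamma_S(x)=\bigcup_{u\in\Q^S}\pi_S(x,c_u)$ is consistent.
\item $S$ is free for $a$ if and only if all its finite subsets are.
\item If $\tp(a)$ is $\NTP_2$ and $S$ is finite and not free for $a$, then there are $\phi\in\pi_S$ and $k<\omega$ such that $\{\phi(x,c_{S,s})\}_{s\in\Q}$ is $k$-inconsistent.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $(\bar c'_i)_{i\in S}$ witnesses freeness, then $a\models\bigcup_u\pi_S(x,c'_u)$, so $\Gamma_S$ is consistent. Conversely, let $a^*\models\Gamma_S$. By Ramsey's theorem and compactness, extract from $(\bar c_i)_{i\in S}$ an array $(\bar c^*_i)_{i\in S}$ mutually indiscernible over $a^*$. It has the same type as $(\bar c_i)_{i\in S}$, and $a^*c^*_{S,0}\equiv ac_{S,0}$. Apply an automorphism sending $a^*c^*_{S,0}$ to $ac_{S,0}$.

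(2) follows from (1) by compactness.

(3) Let $S=\{1,\dots,n\}$. The sequence $(c_{S,s})_{s\in\Q}$ is indiscernible. So if the conclusion fails, then $\bigcup_s\pi_S(x,c_{S,s})$ is consistent. For $l\leq n$ let $\Gamma^l$ be the union of the types $\pi_S(x,c_u)$ over those $u$ such that, for some $r<\omega$,
\[
u(1),\dots,u(l)\in[r,r+1)\quad\text{and}\quad u(l+1)=\dots=u(n)=r.
\]
Then $\Gamma^0$ is consistent. On the other hand $\Gamma^n$ is inconsistent, by (1) and mutual indiscernibility. Fix $l$ such that $\Gamma^l$ is consistent and $\Gamma^{l+1}$ is not. For $\phi\in\pi_S$, $N<\omega$ and a finite $F\subseteq[0,1)$, put
\[
\psi_{j,\epsilon}(x)=\bigwedge_{jN\leq r<(j+1)N}\ \bigwedge_{t_1,\dots,t_l\in F}\phi(x,c_{1,r+t_1},\dots,c_{l,r+t_l},c_{l+1,r+\epsilon},c_{l+2,r},\dots,c_{n,r}),
\]
where $j<\omega$ and $\epsilon\in[0,1)$. By compactness, $\phi,N,F$ can be chosen so that $\{\psi_{0,\epsilon}\}_\epsilon$ is inconsistent. For each $j$ the parameters of $(\psi_{j,\epsilon})_\epsilon$ form an indiscernible sequence, whose type does not depend on $j$. Hence there is $k$ such that every $\{\psi_{j,\epsilon}\}_\epsilon$ is $k$-inconsistent.

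Given $(\epsilon_j)_{j<\omega}$, consider the map which sends $c_{l+1,r}$ to $c_{l+1,r+\epsilon_j}$ for all integers $jN\leq r<(j+1)N$ and fixes the other rows. It is elementary, and the image of $\Gamma^l$ under it implies $\tp(a)\cup\{\psi_{j,\epsilon_j}\}_{j<\omega}$. So this set is consistent, contradicting that $\tp(a)$ is $\NTP_2$.
\end{proof}

\section{Separated families}\label{sec:sep}

In this section and the next, $p(x)$ is a fixed $\NTP_2$ partial type. We write $p^q$ for $p(x_1)\cup\dots\cup p(x_q)$.

\begin{defn}
A family $(P_s)_{s\in J}$ of small subsets of $p^q(\M)$ is \emph{$(\phi,k)$-separated} if there are $(d_s)_{s\in J}$ such that $P_s\subseteq\phi(\M,d_s)$ for all $s$, and any $k$ of the formulas $\phi(\bar x,d_s)$ with distinct indices are inconsistent. It is \emph{$(\phi,k)$-separated inside $p$} if in addition each $d_s$ can be taken to be a finite tuple of realizations of $p$. We omit $(\phi,k)$ to mean that this holds for some formula $\phi$ and some $k<\omega$.
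\end{defn}

\begin{rem}\label{rem:compact}
For fixed $(\phi,k)$, both properties are invariant under automorphisms. By compactness, each holds for $(P_s)_{s\in J}$ if and only if it holds for all finite families $(P^0_s)_{s\in J_0}$ with $J_0\subseteq J$ and $P^0_s\subseteq P_s$ finite.
\end{rem}

We will use the $\NTP_2$ assumption in the following form. Here $n^n$ is the set of functions from $n$ to $n$.

\begin{lem}\label{lem:partitions}
There are no $q$, $\psi$ and $k$ with the following property: for every $n<\omega$ there are realizations $(a_\eta)_{\eta\in n^n}$ of $p^q$ such that for each $\alpha<n$ the family $(\{a_\eta:\eta(\alpha)=t\})_{t<n}$ is $(\psi,k)$-separated.
\end{lem}

\begin{proof}
Suppose there are, and let $(d_{\alpha,t})_{t<n}$ witness the separation for $\alpha$. Then $a_\eta$ realizes $p^q\cup\{\psi(\bar x,d_{\alpha,\eta(\alpha)})\}_{\alpha<n}$. As $n$ is arbitrary, compactness shows that $p^q$ is not $\NTP_2$, contrary to Fact \ref{fact:basic}(2).
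\end{proof}

\begin{lem}\label{lem:product}
Let $q\geq1$ and let $P^1_n,\dots,P^q_n$, for $n<\omega$, be enumerated subsets of $p(\M)$ such that the sequence $(P^1_n,\dots,P^q_n)_{n<\omega}$ is indiscernible. If $(P^1_n\times\dots\times P^q_n)_{n<\omega}$ is separated inside $p$, then so is $(P^j_n)_{n<\omega}$ for some $j$.
\end{lem}

\begin{proof}
We use induction on $q$, the case $q=1$ being trivial. Let $Q_n=P^2_n\times\dots\times P^q_n$, and let the formulas $\phi(x,\bar x',d_n)$ witness the assumption. By Ramsey's theorem, compactness and an automorphism, we may assume that $(P^1_n,\dots,P^q_n,d_n)_{n<\omega}$ is indiscernible. Consider
\[
p(x)\cup\{\phi(x,b,d_n):n<\omega,\ b\in Q_n\}.
\]
If some $a$ realizes this set, then the formulas $\phi(a,\bar x',d_n)$ separate $(Q_n)_n$ inside $p$, and the inductive hypothesis applies.

Otherwise there are a finite conjunction $\chi(x)$ of formulas of $p$ and elements $b_{n,1},\dots,b_{n,m}\in Q_n$, occupying the same positions in the enumeration for all $n$, such that
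\[
\Big\{\chi(x)\wedge\bigwedge_{j\leq m}\phi(x,b_{n,j},d_n)\Big\}_{n<\omega}
\]
is inconsistent. By indiscernibility it is $k'$-inconsistent for some $k'$. Its $n$-th member holds on $P^1_n$, so $(P^1_n)_n$ is separated inside $p$.
\end{proof}

\begin{defn}
Let $(e_u)_{u\in\Q^I}$ be an indiscernible grid in $p(\M)$, let $S\subseteq I$ and $i\in I\setminus S$. We say that the coordinate $i$ is \emph{separated over $S$} if the family of slices
\[
\{e_u:u\text{ is }0\text{ on }S\text{ and }u(i)=s\},\qquad s\in\Q,
\]
is separated inside $p$.
\end{defn}

\section{Transitivity of non-separation}\label{sec:trans}

Fix an indiscernible grid $(e_u)_{u\in\Q^I}$ in $p(\M)$. We will show that if a coordinate is not separated, then we can change its values on a configuration of points without destroying a given separation of that configuration.

For the next two lemmas, fix $S\subseteq I$ and $i\in I\setminus S$ such that \emph{$i$ is not separated over $S$}. Let $R=I\setminus(S\cup\{i\})$; both $S$ and $R$ may be empty. For $\sigma,s\in\Q$ and $v\in\Q^R$, let $e(\sigma,s,v)$ be $e_u$, where $u$ is constantly $\sigma$ on $S$, $u(i)=s$, and $u$ extends $v$. A rational number in the third place stands for the constant function with that value.

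Fix also an integer $m\geq1$. A \emph{step function} is a map $[0,m)\to\Q$ which is constant on $[j,j+1)$ for each integer $j<m$. Fix a step function $f$. For a step function $g$ and a finite $X\subseteq[0,m)$, put
\[
e^g_X=\big(e(f(r),g(r),r)\big)_{r\in X}.
\]

The first lemma is an amalgamation statement.

\begin{lem}\label{lem:amalg}
Let $A,B,X\subseteq[0,m)$ be finite and pairwise disjoint. Let $g$ be a step function, and let $\delta\in\Q$ satisfy $g(r)+\delta>g(r')$ for all $r\in X$ and $r'\in B$. Then there is a tuple $a$ with
\[
a\,e^g_A\equiv e^g_X\,e^g_A\qquad\text{and}\qquad a\,e^g_B\equiv e^{g+\delta}_X\,e^g_B.
\]
\end{lem}

\begin{proof}
If $A=\emptyset$, take $a=e^{g+\delta}_X$. Let $A\neq\emptyset$ and suppose that there is no such $a$. By compactness there are formulas $\theta_A(\bar x,\bar y)\in\tp(e^g_X,e^g_A)$ and $\theta_B(\bar x,\bar z)\in\tp(e^{g+\delta}_X,e^g_B)$ such that $(e^g_A,e^g_B)$ satisfies
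\[
\gamma(\bar y,\bar z):=\neg\exists\bar x\,\big(\theta_A(\bar x,\bar y)\wedge\theta_B(\bar x,\bar z)\big).
\]
Choose a rational $\Delta>\max g-\min g$, and put $g_n=g+n\Delta$ for $n<\omega$. Choose pairwise disjoint open intervals $K_r\ni r$ for $r\in A\cup B\cup X$. For $r\in A$ let
\[
P^r_n=\{e(f(r),g_n(r),v):v\in (K_r)^R\},
\]
enumerated by $v$. By the choice of $\Delta$, the sequence $((P^r_n)_{r\in A})_{n<\omega}$ is indiscernible.

If $b\in\prod_{r\in A}P^r_n$, then the indices of $(b,e^{g_n}_X,e^{g_n}_B)$ and of $(e^g_A,e^g_X,e^g_B)$ have the same order type in every coordinate. So $b$ satisfies
\[
\xi_n(\bar y):=\theta_A(e^{g_n}_X,\bar y)\wedge\gamma(\bar y,e^{g_n}_B).
\]
Let $n<n'$. We have $e^{g_{n'}}_Xe^{g_n}_B\equiv e^{g+\delta}_Xe^g_B$, because on both sides the $i$-th coordinates on $X$ lie above all those on $B$, and the remaining order relations agree. Hence $\models\theta_B(e^{g_{n'}}_X,e^{g_n}_B)$, and so $\theta_A(e^{g_{n'}}_X,\bar y)$ implies $\neg\gamma(\bar y,e^{g_n}_B)$. Thus $\xi_n\wedge\xi_{n'}$ is inconsistent.

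We have shown that $(\prod_{r\in A}P^r_n)_{n<\omega}$ is separated inside $p$. By Lemma \ref{lem:product}, so is $(P^r_n)_{n<\omega}$ for some $r\in A$. But every finite part of the family $(\{e(0,s,v):v\in\Q^R\})_{s\in\Q}$ is conjugate to a finite part of $(P^r_n)_{n<\omega}$. By Remark \ref{rem:compact}, $i$ is separated over $S$, a contradiction.
\end{proof}

Now fix a formula $\phi(x,y)$ and $k<\omega$. Call a step function $g$ \emph{good} if the family
\[
\{e(f(r),g(r),r):r\in[0,m),\ f(r)=s\},\qquad s\in\operatorname{ran}f,
\]
is $(\phi,k)$-separated. The separating parameters are arbitrary here.

\begin{lem}\label{lem:move}
Let $g$ be good and let $j<m$. Let $g'$ be a step function which agrees with $g$ outside $[j,j+1)$ and satisfies $g'(j)>\max g$. Then $g'$ is good.
\end{lem}

\begin{proof}
Put $\delta=g'(j)-g(j)$, and let $w=(w_s)_{s\in\operatorname{ran}f}$ be a tuple of copies of $y$. For a finite $Y\subseteq[0,m)$, let $\rho_Y((x_r)_{r\in Y},w)$ be the formula
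\[
\text{``$\{\phi(x,w_s)\}_{s}$ is $k$-inconsistent''}\ \wedge\ \bigwedge_{r\in Y}\phi(x_r,w_{f(r)}).
\]
Suppose that $g'$ is not good. By compactness there are finite sets $\emptyset\neq X\subseteq[j,j+1)$ and $B\subseteq[0,m)\setminus[j,j+1)$ such that $(e^{g+\delta}_X,e^g_B)$ satisfies
\[
\beta(\bar x,\bar z):=\neg\exists w\,\big(\rho_X(\bar x,w)\wedge\rho_B(\bar z,w)\big).
\]
We will contradict Lemma \ref{lem:partitions} for $q=|X|$, using the formula
\[
\psi(\bar x;\bar z,w):=\rho_X(\bar x,w)\wedge\beta(\bar x,\bar z).
\]

Fix $n<\omega$. Take translates $X_\eta$ ($\eta\in n^n$) of $X$ and $B_t$ ($t<n$) of $B$ by pairwise distinct positive rationals, all smaller than the least distance between two distinct points of $X\cup B\cup\mathbb{Z}$. These sets are pairwise disjoint, and the natural bijection $X\cup B\to X_\eta\cup B_t$ preserves the order and integer parts. Put
\[
a_\eta=e^g_{X_\eta},\qquad a'_\eta=e^{g+\delta}_{X_\eta},\qquad b_t=e^g_{B_t}.
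\]
By indiscernibility of the grid, and because $g$ is good, we have:
\begin{enumerate}
\item[(a)] $\models\beta(a'_\eta,b_t)$ for all $\eta$ and $t$;
\item[(b)] there is $d$ with $\models\rho_X(a_\eta,d)\wedge\rho_B(b_t,d)$ for all $\eta$ and $t$.
\end{enumerate}

Fix $\alpha<n$. Write $\bar a_t=(a_\eta)_{\eta(\alpha)=t}$ and $\bar a'_t=(a'_\eta)_{\eta(\alpha)=t}$. By downward induction on $t<n$ we choose $\bar a^*_t=(a^*_\eta)_{\eta(\alpha)=t}$ such that
\begin{enumerate}
\item[(c)] $\bar a^*_t\,\bar a^*_{>t}\,b_{<t}\equiv\bar a_t\,\bar a_{>t}\,b_{<t}$;
\item[(d)] $\bar a^*_t\,b_t\equiv\bar a'_t\,b_t$.
\end{enumerate}
Suppose that $\bar a^*_{>t}$ has been chosen. By (c) for $t+1$, there is an automorphism $\tau$ fixing $b_{\leq t}$ and sending $\bar a_{>t}$ to $\bar a^*_{>t}$; for $t=n-1$ take the identity. Apply Lemma \ref{lem:amalg} to $g$ and $\delta$, with the sets
\[
\bigcup_{t'<t}B_{t'}\cup\bigcup_{\eta(\alpha)>t}X_\eta,\qquad B_t,\qquad\bigcup_{\eta(\alpha)=t}X_\eta
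\]
in the roles of $A$, $B$, $X$. Its hypothesis holds since $g(j)+\delta>\max g$. We obtain $\bar a$ with $\bar a\,\bar a_{>t}b_{<t}\equiv\bar a_t\bar a_{>t}b_{<t}$ and $\bar a\,b_t\equiv\bar a'_tb_t$. Then $\bar a^*_t=\tau(\bar a)$ satisfies (c) and (d).

By (b) and (c), for each $t<n$ there is $d_t$ such that
\[
\models\rho_X(a^*_\eta,d_t)\ \text{ whenever }\eta(\alpha)=t,\qquad\models\rho_B(b_{t'},d_t)\ \text{ whenever }t'<t.
\]
Together with (a) and (d), this gives $\models\psi(a^*_\eta;b_t,d_t)$ whenever $\eta(\alpha)=t$. Moreover, if $t'<t$, then $\rho_X(\bar x,d_t)$ implies $\neg\beta(\bar x,b_{t'})$, with $d_t$ as the witness for $w$. Hence the formulas $\psi(\bar x;b_t,d_t)$, $t<n$, are pairwise inconsistent.

So the family $(\{a^*_\eta:\eta(\alpha)=t\})_{t<n}$ is $(\psi,2)$-separated. By (c) for $t=0$ we have $(a^*_\eta)_\eta\equiv(a_\eta)_\eta$, and therefore $(\{a_\eta:\eta(\alpha)=t\})_{t<n}$ is $(\psi,2)$-separated as well. The tuples $a_\eta$ do not depend on $\alpha$, and $\psi$ does not depend on $n$. This contradicts Lemma \ref{lem:partitions}.
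\end{proof}

We now drop the choices of $S$, $i$, $m$, $f$, $\phi$ and $k$, and keep only the grid.

\begin{prop}\label{prop:trans}
Let $n\geq1$ and let $i_1,\dots,i_n\in I$ be distinct. Assume that $i_l$ is not separated over $\{i_1,\dots,i_{l-1}\}$ for each $1\leq l\leq n$. Then the family
\[
\{e_u:u(i_1)=\dots=u(i_n)=s\},\qquad s\in\Q,
\]
is not separated, even using parameters from outside $p(\M)$.
\end{prop}

\begin{proof}
Suppose that it is $(\phi,k)$-separated. For $0\leq l\leq n$ and $s,r\in\Q$, let $e^l_{s,r}$ be $e_u$, where $u$ equals $s$ on $\{i_1,\dots,i_l\}$ and $r$ elsewhere. Consider the statement
\begin{enumerate}
\item[$(*)_l$] for every finite $Y\subseteq\Q$ and every $f:Y\to\Q$, the family $(\{e^l_{s,r}:r\in Y,\ f(r)=s\})_{s\in f(Y)}$ is $(\phi,k)$-separated.
\end{enumerate}
Our assumption implies $(*)_n$. We show that $(*)_l$ implies $(*)_{l-1}$ for $l\geq1$.

By indiscernibility it suffices to verify $(*)_{l-1}$ for $Y=\{0,\dots,m-1\}$. Extend the given $f$ to a step function on $[0,m)$, and use the notation above with $S=\{i_1,\dots,i_{l-1}\}$ and $i=i_l$. Since $e(f(r),f(r),r)=e^l_{f(r),r}$, the step function $f$ is good by $(*)_l$ and Remark \ref{rem:compact}. Applying Lemma \ref{lem:move} successively for $j=0,\dots,m-1$, we get a good $g$ with $g(0)<\dots<g(m-1)$. Then
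\[
\big(e(f(j),g(j),j)\big)_{j<m}\equiv\big(e(f(j),j,j)\big)_{j<m}=\big(e^{l-1}_{f(j),j}\big)_{j<m},
\]
which gives $(*)_{l-1}$.

Hence $(*)_0$ holds. But $e^0_{s,r}$ does not depend on $s$. So $(*)_0$ says that every partition of a finite part of the sequence $(e^0_{0,r})_{r\in\Q}$ is $(\phi,k)$-separated, contradicting Lemma \ref{lem:partitions} for $q=1$.
\end{proof}

\section{Sub-additivity of burden}\label{sec:subadd}

\begin{thm}\label{thm:rows}
Let $p(x)$ be a partial type over $C$ and let $\kappa\geq1$ be a finite or infinite cardinal. The following are equivalent:
\begin{enumerate}
\item $p$ has no $\inp$-pattern of depth $\kappa$.
\item For every $a\models p$ and every array $(\bar c_i)_{i\in I}$ mutually indiscernible over $C$, some $S\subseteq I$ with $|I\setminus S|<\kappa$ is free for $a$ over $C$.
\end{enumerate}
\end{thm}

\begin{proof}
(2)$\Rightarrow$(1): Suppose that $p$ has a mutually indiscernible $\inp$-pattern of depth $\kappa$, and let $a\models p(x)\cup\{\phi_i(x,c_{i,0})\}_{i\in I}$. By Lemma \ref{lem:free}(1), no non-empty set of rows is free for $a$. So (2) fails.

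(1)$\Rightarrow$(2): Note that $p$, and hence $\tp(a)$, is $\NTP_2$. ``Free'' will mean free for $a$.

\emph{Case 1: $\kappa$ and $I$ are finite.} Let $(e_u)_{u\in\Q^I}$ be given by Lemma \ref{lem:grid}. Choose a maximal, possibly empty, sequence $i_1,\dots,i_n$ of distinct elements of $I$ such that each $i_l$ is not separated over $\{i_1,\dots,i_{l-1}\}$. Let $S=\{i_1,\dots,i_n\}$.

By maximality, every $i\in I\setminus S$ is separated over $S$, say by the formulas $(\psi_i(x,d_{i,s}))_{s\in\Q}$. If $u\in\Q^I$ is $0$ on $S$, then $e_u$ realizes $p(x)\cup\{\psi_i(x,d_{i,u(i)})\}_{i\in I\setminus S}$. So these rows form an $\inp$-pattern in $p$, and $|I\setminus S|<\kappa$.

Suppose that $S$ is not free; in particular $n\geq1$. Let $\phi$ and $k$ be given by Lemma \ref{lem:free}(3). Since $e_uc_u\equiv ac_{I,0}$, the formula $\phi(x,c_{S,s})$ holds of every $e_u$ with $u$ constantly $s$ on $S$. This contradicts Proposition \ref{prop:trans}.

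\emph{Case 2: $\kappa$ is finite and $I$ is infinite.} For finite $F\subseteq I$, let $\mathcal{Z}_F$ be the set of $Z\subseteq I$ such that $|Z|<\kappa$ and $F\setminus Z$ is free. It is closed in $2^I$, it is non-empty by Case 1, and it decreases as $F$ grows. Take $Z\in\bigcap_F\mathcal{Z}_F$. Then $I\setminus Z$ is free by Lemma \ref{lem:free}(2).

\emph{Case 3: $\kappa$ is infinite.} Let $\mathcal{F}$ be a maximal family of pairwise disjoint finite subsets of $I$ which are not free. For each $F\in\mathcal{F}$, Lemma \ref{lem:free}(3) gives a $k_F$-inconsistent row $\{\phi_F(x,c_{F,s})\}_{s\in\Q}$ with $\models\phi_F(a,c_{F,0})$. By mutual indiscernibility these rows form an $\inp$-pattern in $p$. So $|\mathcal{F}|<\kappa$, and hence $|\bigcup\mathcal{F}|<\kappa$. By maximality and Lemma \ref{lem:free}(2), $I\setminus\bigcup\mathcal{F}$ is free.
\end{proof}

\begin{thm}\label{thm:main}
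In any theory, for all tuples $a,b$ and every set $C$,
\[
\bdn(ab/C)\leq\bdn(a/C)+\bdn(b/aC).
\]
\end{thm}

\begin{proof}
We may assume that $\bdn(a/C)<\infty$. Let $(\bar c_i,\phi_i(x,y,z_i),k_i)_{i\in I}$ be an $\inp$-pattern in $\tp(ab/C)$. By Fact \ref{fact:basic}(1) and an automorphism over $C$, we may assume that the array is mutually indiscernible over $C$ and that $\models\phi_i(a,b,c_{i,0})$ for all $i$.

By Theorem \ref{thm:rows}, there is $S\subseteq I$ with $|I\setminus S|\leq\bdn(a/C)$ which is free for $a$ over $C$. Let $(\bar c'_i)_{i\in S}$ witness this. For $i\in S$ the set $\{\phi_i(a,y,c'_{i,s})\}_{s\in\Q}$ is $k_i$-inconsistent, and $\models\phi_i(a,b,c'_{i,0})$ because $c'_{i,0}=c_{i,0}$. As $(\bar c'_i)_{i\in S}$ is mutually indiscernible over $Ca$, these rows form an $\inp$-pattern in $\tp(b/aC)$. Thus $|S|\leq\bdn(b/aC)$, and the bound on $|I|$ follows.
\end{proof}

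Following \cite{She90,Che14}, for one-sorted $T$ let $\kappa^n_{\inp}(T)$ be the least cardinal which is not the depth of an $\inp$-pattern in $n$ variables. If $\kappa^1_{\inp}(T)$ is infinite, then all $\kappa^n_{\inp}(T)$ are equal \cite[Corollary 2.9]{Che14}. We can now compute them in the remaining case.

\begin{cor}\label{cor:product}
\leavevmode
\begin{enumerate}
\item If $p(x)$ and $q(y)$ are consistent partial types in disjoint variables, then
\[
\bdn(p(x)\cup q(y))=\bdn(p)+\bdn(q).
\]
\item If $\kappa^1_{\inp}(T)=m+1$ is finite, then $\kappa^n_{\inp}(T)=nm+1$ for all $n\geq1$. In particular, if $\M$ has burden $1$, then $\M^n$ has burden $n$.
\item If $h:X\to Y$ is a definable surjection, then $\bdn(X)\leq\bdn(Y)+\sup_{b\in Y}\bdn(h^{-1}(b))$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $C$ be a set over which all the data are defined.

(1) The rows of a pattern in $p$ together with the rows of a pattern in $q$ form a pattern in $p\cup q$. Conversely, by Fact \ref{fact:basic}(1), the depth of a pattern in $p\cup q$ is at most $\bdn(ab/C)$ for some $a\models p$ and $b\models q$. Apply Theorem \ref{thm:main}.

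(2) follows from (1) by induction on $n$.

(3) For $a\in X$ we have $\bdn(a/C)\leq\bdn(h(a)a/C)\leq\bdn(h(a)/C)+\bdn(a/h(a)C)$. Conclude by Fact \ref{fact:basic}(1).
\end{proof}

\section{Witnessing burden inside a type}\label{sec:inside}

The hypothesis of Proposition \ref{prop:trans} concerns only parameters from $p(\M)$, while its conclusion concerns all parameters. This has a consequence already for $n=1$.

\begin{thm}\label{thm:inside}
Let $T$ be any theory and let $p(x)$ be an $\NTP_2$ partial type over $C$. If $p$ has an $\inp$-pattern of depth $\kappa$, then it has one of depth $\kappa$ whose formulas are over $C$, whose array is mutually indiscernible over $C$, and whose entries are finite tuples of realizations of $p$.
\end{thm}

\begin{proof}
Let $(\bar c_i,\phi_i,k_i)_{i\in I}$ be a mutually indiscernible $\inp$-pattern in $p$ with $|I|=\kappa$. Take $a\models p(x)\cup\{\phi_i(x,c_{i,0})\}_{i\in I}$, and let $(e_u)_{u\in\Q^I}$ be given by Lemma \ref{lem:grid}.

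For each $i\in I$, the slices $\{e_u:u(i)=s\}$ are separated by the formulas $\phi_i(x,c_{i,s})$. By Proposition \ref{prop:trans} with $n=1$, they are separated inside $p$, say by $(\psi_i(x,d_{i,s}))_{s\in\Q}$. For every $u\in\Q^I$, the tuple $e_u$ realizes $p(x)\cup\{\psi_i(x,d_{i,u(i)})\}_{i\in I}$. So these rows form an $\inp$-pattern in $p$ of depth $\kappa$. Finally, extract a mutually indiscernible array from $(d_{i,s})$. It is again an $\inp$-pattern in $p$, and its entries are still tuples of realizations of $p$.
\end{proof}

Two standard examples show that the statement cannot be strengthened in the obvious ways.

\begin{example}
\leavevmode
\begin{enumerate}
\item The $\NTP_2$ assumption is needed. Let $T$ be the model completion of the two-sorted theory of a parametrized family of equivalence relations, and let $p(x)$ define the sort on which the relations live. Then $p$ has $\inp$-patterns of every depth. By quantifier elimination the structure induced on $p(\M)$ over $\emptyset$ is that of a pure set. So patterns with parameters from $p(\M)$ have depth at most $1$.
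\item Unlike for dp-rank \cite[Theorem 5.3]{Che14}, tuples cannot be replaced by single realizations, even after enlarging $C$. Let $T$ be the theory of the Fra\"iss\'e limit of finite sets with two linear orders. It is NIP, and intervals in the two orders give an $\inp$-pattern of depth $2$ in $x=x$. Let $(c_s)_{s\in\Q}$ be a $C$-indiscernible sequence of singletons, and let $\phi(x,y)$ be a formula over $C$ such that $\phi(x,c_0)$ has infinitely many solutions. Then $\phi(\M,c_0)$ contains the intersection of two non-empty open intervals, one for each order, with endpoints in $C\cup\{c_0,\pm\infty\}$. In each order the corresponding intervals for the $c_s$ are nested, so $\{\phi(x,c_s)\}_{s\in\Q}$ is consistent. Hence such a row cannot occur in a pattern of depth $2$.
\end{enumerate}
\end{example}

\end{document}
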